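\documentclass[3p,11pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfD}{\mathbf{D}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\bfI}{\mathbf{I}}
\newcommand{\bfJ}{\mathbf{J}}
\newcommand{\bfM}{\mathbf{M}}
\newcommand{\bfX}{\mathbf{X}}
\newcommand{\bfY}{\mathbf{Y}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfv}{\mathbf{v}}
\newcommand{\bfone}{\boldsymbol{1}}
\newcommand{\bfPhi}{\boldsymbol{\Phi}}
\newcommand{\bfPsi}{\boldsymbol{\Psi}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\GH}{\operatorname{GH}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
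\newtheorem{example}[theorem]{Example}

\begin{document}
\begin{frontmatter}
\title{Polyphase tight frames and affine resolvable designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An affine resolvable design is a block design whose blocks fall into parallel classes of size $s$, with nonparallel blocks meeting in a constant number of points.
Such designs are equivalent to saturated orthogonal arrays on $s$ symbols, and are extremal objects in both statistics and coding theory.
In every published example, $s$ is a prime power.
We show that it need not be.
For every multiple $s$ of $4$ and every sufficiently large $d$, we construct an affine resolvable design with the parameters that the hyperplanes of a $d$-dimensional affine space of order $s$ would have.
The first new case is $s=12$.
The construction is built from rank-deficient matrices of monomials over a finite abelian group whose columns, at every nontrivial character, form a tight frame for their span.
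\end{abstract}
\end{frontmatter}

\section{Introduction}

An \textit{orthogonal array} of strength two is a sequence of $k\geq2$ functions from an $n$-element set to an $s$-element set, any two of which take each of the $s^2$ possible pairs of values equally often.
A classical bound~\cite{PlackettB46,Rao47} states that
\begin{equation}
\label{eq.Rao}
k\leq\frac{n-1}{s-1}.
\end{equation}
Equality holds precisely when the level sets of the functions are the blocks of an \textit{affine (resolvable) design}~\cite{Bose42,PlackettB46}.
This is a balanced incomplete block design whose blocks are partitioned into parallel classes of size $s$, with blocks from different classes meeting in a constant number of points.
Affine designs give optimal main-effect experiments, equidistant codes that attain the Plotkin bound, and symmetric designs~\cite{HedayatSS99,Wallis71}.

There are two classical sources of examples.
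Hadamard matrices give affine designs with $s=2$, and hyperplanes over the field of order $s$ give affine designs with $n=s^d$.
To our knowledge, every published example has the parameters of one of these; see~\cite{Shrikhande76}, and~\cite{Bagchi21} for a more recent account.
The assertion that no other parameters occur is known as Shrikhande's conjecture.
A basic part of it is that $s$ must be a prime power.
For $n=s^2$ this is the prime power conjecture for projective planes.
Arguments of Bruck--Ryser type exclude some values of $s$ for all $n$, such as $s=6$~\cite{Shrikhande53}.

We show that the prime power restriction fails in high dimensions.

\begin{theorem}
\label{thm.main}
Let $s$ be a positive multiple of $4$.
For every sufficiently large $d$, equality in~\eqref{eq.Rao} is attained with $n=s^d$.
That is, there is an affine $2$-$\bigl(s^d,s^{d-1},\frac{s^{d-1}-1}{s-1}\bigr)$ design.
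\end{theorem}

We use the polyphase language of Fickus, Jasper, Mixon, Peterson and Watson~\cite{FickusJMPW19}, whose matrices resemble ours.
They obtain equiangular tight frames by replacing the ones in an incidence matrix with monomials over an abelian group.
The monomials are chosen so that, at each nontrivial character, the matrix loses rank and its columns form a tight frame for their span.
We construct phased incidence matrices with this tight frame property and a prescribed kernel.
We then fill the zeros of such matrices with the entries of others that act on the kernel.

The closest earlier method is the recursive construction of orthogonal arrays from generalized Hadamard matrices~\cite{Shrikhande64,Jungnickel79}.
It would prove Theorem~\ref{thm.main} given such matrices of all the orders $s,s^2,\dotsc,s^{d-1}$ over a group of order $s$.
Two things stand in its way.
First, the published examples of these matrices are over $p$-groups~\cite{Hiramine13}, so we have to build the ones we use.
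Second, the matrix of order $s$ would itself give a projective plane of order $s$.
The main step of our proof, Theorem~\ref{thm.absorb}, removes the need for the small orders.

We also borrow several standard devices.
These are the summing of matrices with disjoint supports and orthogonal ranges~\cite{Wallis71,Kharaghani85}, orthogonal designs~\cite{GeramitaS79}, the use of Gauss sums to supply a minus sign~\cite{Jungnickel79,deLauneyD94}, cyclotomic difference families~\cite{Wilson72}, and the passage from signed designs to true ones~\cite{GraverJ73,Wilson99}.

Section~2 fixes notation and recasts Theorem~\ref{thm.main} as an orthogonal decomposition.
Section~3 introduces our phased matrices, which we call \textit{arrays}, and states their existence as Theorem~\ref{thm.arrays}.
Section~4 deduces Theorem~\ref{thm.main}, and Section~5 constructs the arrays.

\section{Background}

Theorem~\ref{thm.main} is classical when $s$ is a power of $2$.
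We therefore fix a multiple $s$ of $4$ that has an odd prime factor.
A positive integer is \textit{smooth} if it divides a power of $s$.
Let $\calG$ be the additive group of the product of fields, of distinct characteristics, that has order $s$.
None of these fields has order $2$, so this ring has a unit $\theta$ such that $\theta-1$ is also a unit.

\subsection{Polyphase matrices and weighing matrices}

As in~\cite{FickusJMPW19}, we write members of the group ring of $\calG$ as combinations of \textit{monomials} $z^g$, and call a matrix over this ring a \textit{polyphase matrix}.
Its adjoint is formed by transposing and replacing $z^g$ with $z^{-g}$.
It is evaluated at a character $\gamma$ by replacing $z^g$ with $\gamma(g)$.
Identities between polyphase matrices, including statements about inner products, are asserted at every \textit{nontrivial} character.
In particular $\sum_gz^g=0$.

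A \textit{weighing matrix} of \textit{weight} $a$ is a square matrix $\bfY$ whose entries are monomials or zero and which satisfies $\bfY\bfY^*=a\bfI$.
One of order $n$ with no zero entry is a \textit{generalized Hadamard matrix}, denoted $\GH(n)$.
Both classes are closed under adjoints and tensor products.

\subsection{Saturated spaces}

For $a$ dividing $s^d$, cut $\{0,\dotsc,s^d-1\}$ into $a$ equal intervals.
Suppose a $\calG$-valued function $\varphi$ is \textit{balanced} on each interval $I$, meaning it takes all values equally often there.
The $a(s-1)$ functions $\bfone_I\cdot(\gamma\circ\varphi)$, with $\gamma$ nontrivial, are then orthogonal.
We call their span a \textit{space of width $a$}.
A space of functions is \textit{saturated} if it is an orthogonal sum of spaces of width $1$.

Two balanced functions take all pairs of values equally often if and only if their spaces of width $1$ are orthogonal.
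So Theorem~\ref{thm.main} says that $\bfone^\perp$ is saturated.
Identifying base $s$ digits with members of $\calG$, the $(j+1)$st digit from the left defines a space $S_j$ of width $s^j$, and
\begin{equation}
\label{eq.levels}
\bfone^\perp=S_0\oplus S_1\oplus\dotsb\oplus S_{d-1}.
\end{equation}
The classical recursion takes the following form.

\begin{lemma}
\label{lem.split}
If a $\GH(n)$ exists, then every space of width $an$ is an orthogonal sum of $n$ spaces of width $a$.
\end{lemma}

\begin{proof}
Let $\varphi$ define the space and let $[z^{h(i,j)}]$ be the matrix.
On the $j$th of the $n$ small intervals inside each of the $a$ large ones, put $\varphi_i=\varphi+h(i,j)$.
For each large interval and each $\gamma$, the new functions arise from the old ones by a multiple of a unitary matrix.
\end{proof}

\subsection{Differences and trades}

We need two elementary facts, which are proved in Appendix~A.

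\begin{lemma}
\label{lem.differences}
Let $\Gamma$ be an abelian group of order at least $4$ with $n\Gamma=0$.
The additive subgroup of $\bbZ\Gamma$ generated by the products $(z^{x}-z^{y})(z^{-x'}-z^{-y'})$, where $x,y,x',y'$ are distinct, contains $n(z^g-z^h)$ for all nonzero $g,h\in\Gamma$.
\end{lemma}

A \textit{trade} is a formal integer combination of $r$-subsets of a finite set such that, for each point, the coefficients of the subsets containing it sum to zero.
Given disjoint pairs $\{x_i^0,x_i^1\}$, $i=1,\dotsc,k$, and an $(r-k)$-set $S$ that avoids them, the \textit{$k$-cube} with these pairs and \textit{base} $S$ is
\begin{equation*}
\sum_{\epsilon\in\{0,1\}^k}(-1)^{\epsilon_1+\dotsb+\epsilon_k}\bigl[S\cup\{x_1^{\epsilon_1},\dotsc,x_k^{\epsilon_k}\}\bigr].
\end{equation*}

\begin{lemma}[cf.~\cite{GraverJ73}]
\label{lem.trades}
If $2\leq r\leq n-2$, then every trade of $r$-subsets of an $n$-set is an integer combination of $2$-cubes.
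\end{lemma}

Besides the four-square theorem and the prime number theorem for arithmetic progressions, we quote two published results.

\begin{lemma}[\cite{WallisW75}]
\label{lem.real}
For every prime $\ell$ there is a $\{0,\pm1\}$-matrix $\bfM$ of order $\ell^2+\ell+1$ with $\bfM\bfM^{\mathrm T}=\ell^2\bfI$.
\end{lemma}

\begin{lemma}[\cite{Wilson72}]
\label{lem.cyclotomy}
Fix $k$ and $N$, and let $P\equiv1\bmod N$ be a sufficiently large prime.
For any cosets $C_{ij}$ of the $N$th powers in $\bbZ_P^\times$, there are $a_1,\dotsc,a_k\in\bbZ_P$ with $a_j-a_i\in C_{ij}$ whenever $i<j$.
\end{lemma}

\section{Polyphase arrays}

Fix $b=s^i$ with $i\geq1$, and let $\calB=\calG^i$.

\begin{definition}
A \textit{short tile} is a monomial.
A \textit{long tile} is a matrix $[z^{f(x-x')}]_{x,x'\in\calB}$ where $f:\calB\to\calG$ is balanced.
A \textit{short array} or \textit{long array} of \textit{order} $m$ and \textit{parameter} $\eta$ is an $m\times m$ matrix $\bfPhi$ whose entries are zero or tiles of that kind, and which satisfies, respectively,
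\begin{equation}
\label{eq.array}
\bfPhi\bfPhi^*=\eta\bfI_m
\qquad\text{or}\qquad
\bfPhi\bfPhi^*=b^2\eta\,\bfI_m\otimes(\bfI_b-\tfrac1b\bfJ_b).
\end{equation}
\end{definition}

Here $\bfJ$ is an all-ones matrix.
A short array is just a weighing matrix.
A long array, viewed as a $bm\times bm$ matrix, has rank $(b-1)m$ and satisfies the tight frame equation $\bfPhi\bfPhi^*\bfPhi=b^2\eta\bfPhi$ used in~\cite{FickusJMPW19}.
Since long tiles have zero row and column sums, $\bfPhi^*\bfPhi=\bfPhi\bfPhi^*$ in both cases.
Comparing diagonal entries, each row and column of a short array has $\eta$ tiles, and each row and column of a long array has $(b-1)\eta$ tiles.

\begin{example}
Suppose for a moment that $\calG=\calB$ is a field.
For nonzero $j,k\in\calG$, take the $(j,k)$th tile to be given by $f(x)=jkx$.
At $\gamma$, this tile is $b$ times the projection onto the character $x\mapsto\gamma(jkx)$.
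We obtain a long array of order $b-1$ and parameter $1$.
Without a field, we will need much larger parameters.
\end{example}

The two row counts sum to $b\eta$, which suggests fitting the two kinds of rows together.

\begin{definition}
Given $\eta$, call the members of $\bbZ_{b\eta}$ \textit{sites}.
A \textit{short set} consists of $\eta$ sites and a \textit{long set} consists of $(b-1)\eta$ sites.
A \textit{placement} of an array with parameter $\eta$ is an injection from its $m$ columns to the sites.
It \textit{uses} the sites in its image, and its \textit{sets} are the images of the supports of its $m$ rows.
\end{definition}

In the following result, which is proved in Section~5, a \textit{signed family} of placements is a formal integer combination of them.
Its sets and its uses are counted with these coefficients.

\begin{theorem}
\label{thm.arrays}
Let $p$ be a prime dividing $s$.
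There is a smooth number $\nu$ such that the following hold for infinitely many powers $u$ of $p$, every divisor $\lambda$ of $b$, and $\eta=\lambda\nu u^2$.
\begin{enumerate}
\item[(a)]
For each of the two kinds, there are arrays with parameter $\eta$ and order at most $b\eta$.
The greatest common divisor of their orders divides $4$ times a power of $p$, and it is a power of $p$ if $\lambda=1$.
\item[(b)]
There is a power $\pi$ of $p$ such that $\pi$ times any trade of long sets is the sum of the sets of a signed family of placements of long arrays that uses each site zero times.
\end{enumerate}
\end{theorem}

Call a multiset of short and long sets \textit{matched} if it can be partitioned into complementary pairs.
Call a family of placements \textit{$t$-uniform} if each site is used $t$ times by short arrays and $t$ times by long arrays.
Part (b) says that, up to the factor $\pi$, the only obstruction to being matched is an obvious count.

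\begin{lemma}
\label{lem.match}
Let $\eta$ and $\pi$ be as in Theorem~\ref{thm.arrays}.
There is a $t_0\geq1$ with the following properties.
\begin{enumerate}
\item[(i)]
Some $t_0$-uniform family has matched sets.
\item[(ii)]
Suppose we are given $n$ short sets and $n$ long sets, with each site lying in exactly $n$ of these $2n$ sets.
For every sufficiently large multiple $t$ of $t_0$, there is a $t$-uniform family whose sets, together with $\pi$ copies of the given sets, are matched.
\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many placements of arrays with parameter $\eta$.
Take all the short ones with one positive multiplicity and all the long ones with another, chosen so that the family is $t_0$-uniform for some $t_0$.
It has $b\eta t_0$ sets of each kind, and it is invariant under all permutations of the sites.
This gives (i).

In (ii), the complements of the given short sets, minus the given long sets, form a trade.
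Add the signed family that Theorem~\ref{thm.arrays}(b) provides for this trade to $t/t_0$ copies of the family above.
For large $t$, all multiplicities are nonnegative.
\end{proof}

\section{Affine designs from arrays}

We first explain why matched sets are useful.
Take a $t$-uniform family and orthonormal vectors $\bfe_{j,\tau,x}$, where $j$ is a site, $1\leq\tau\leq t$ and $x\in\calB$.
Put $\bfe_{j,\tau}=\sum_x\bfe_{j,\tau,x}$.
At each site, label the uses by long arrays with $\tau=1,\dotsc,t$, and do the same for short arrays.

A row of a placed long array gives $b$ vectors $\bfv_x$, where $\bfv_x$ has row $x$ of each tile as its coefficients on the corresponding vectors $\{\bfe_{j,\tau,x'}\}_{x'\in\calB}$.
A row of a placed short array gives one vector $\bfv$, which has its tiles as coefficients on the corresponding vectors $\bfe_{j,\tau}$.
By~\eqref{eq.array},
\begin{equation}
\label{eq.Gram}
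\langle\bfv_x,\bfv_{x'}\rangle=b^2\eta\,\delta_{x,x'}-b\eta,
\qquad
\langle\bfv,\bfv\rangle=b\eta.
\end{equation}
Each $\bfv_x$ is orthogonal to every $\bfe_{j,\tau}$, and vectors from different rows or different placements are orthogonal.
Now suppose that the sets are matched.
For each complementary pair, form the $b$ vectors $\bfv+\bfv_x$.
By~\eqref{eq.Gram} all of these are orthogonal, with squared norm $b^2\eta$.
For every $j$ and $x'$, each of them involves $\bfe_{j,\tau,x'}$ for exactly one $\tau$, with a monomial coefficient.

\subsection{Generalized Hadamard matrices of prescribed orders}

\begin{lemma}
\label{lem.transversal}
Let $\eta$ be as in Theorem~\ref{thm.arrays}.
There is a smooth $t_1$ such that, for every sufficiently large multiple $t$ of $t_1$, there is a weighing matrix with columns indexed by $\bbZ_{b\eta}\times\{1,\dotsc,t\}\times\calB$ in which the support of each row has the form $\{(j,\tau(j),x):j\in\bbZ_{b\eta},\,x\in\calB\}$.
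\end{lemma}

\begin{proof}
A $t$-uniform family with matched sets gives $b\eta t$ pairs, and hence the required $b^2\eta t$ rows.
To find one, let $t_2$ be a large power of $s$ and list the sites cyclically $t_2$ times.
By Theorem~\ref{thm.arrays}(a), this list can be cut into runs whose lengths are orders of short arrays and are at most $b\eta$.
Place an array on each run, and do the same for long arrays.
This gives $n=b\eta t_2$ sets of each kind, with each site in $n$ of them.
By Lemma~\ref{lem.match}, a suitable family exists for $t=t_0$ and for $t=\pi t_2+kt_0$ with $k$ large.
The suitable values of $t$ are closed under addition, so we may take $t_1=\gcd(\pi t_2,t_0)$.
\end{proof}

\begin{theorem}
\label{thm.GH}
If $A$ is smooth, then a $\GH(s^j/A)$ exists for all sufficiently large $j$.
\end{theorem}

\begin{proof}
Call a weighing matrix of order $ac$ an \textit{$(a,c)$-system} if its rows can be split into $c\times ac$ matrices $\bfE_1,\dotsc,\bfE_a$, each having exactly one nonzero entry per column.
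If $\bfY$ is a weighing matrix whose order is a multiple of $c$, then stacking
\begin{equation}
\label{eq.stack}
\bfY(\bfI\otimes\bfE_1),\ \dotsc,\ \bfY(\bfI\otimes\bfE_a)
\end{equation}
gives a weighing matrix with $a$ times the order and weight of $\bfY$.
It has no zeros if $\bfY$ has none, and it is an $(aa',c)$-system if $\bfY$ is an $(a',c)$-system.

Apply Lemma~\ref{lem.transversal} with $b=s$, and with $t$ equal to a large power $c$ of $s$.
The adjoint of the resulting matrix is an $(a,c)$-system with $a=s^2\eta$.
By~\eqref{eq.stack}, there is an $(a^k,c)$-system $\bfE$ for every $k$.
Now apply the lemma with $b=c$ and $t=a^k$, for large $k$, to obtain a matrix $\bfY$.
Index the rows of $\bfE$ by pairs $(\tau,x)$, with $\tau$ specifying one of its $a^k$ parts.
Then $\bfY(\bfI\otimes\bfE)$ is a weighing matrix with no zeros.
So a $\GH(n)$ exists for some smooth multiple $n$ of $s$.

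Identify smooth numbers with their vectors of prime exponents in $\bbZ^r$, where $r$ is the number of primes dividing $s$.
The smooth orders of generalized Hadamard matrices form a semigroup $\calH\subseteq\bbZ^r$.
Let $a=s^2\lambda\nu u^2$ come from any instance of Theorem~\ref{thm.arrays} with $b=s$.
By~\eqref{eq.stack}, there is a $k_0$ such that $a^kn^{k_0}\in\calH$ for all $k\geq0$.
Varying $\lambda$ shows that $\calH$ generates the group $\bbZ^r$.
Taking $u$ and then $k$ large shows that $\calH$ has members whose directions are arbitrarily close to any coordinate axis.
Hence the vector of $s$ is a combination, with positive rational coefficients, of finitely many members of $\calH$ that generate $\bbZ^r$.

Let $N$ be a common denominator of these coefficients.
For each $0\leq j<N$, write the vector of $s^j/A$ as an integer combination of the same members.
Adding any large multiple of the vector of $s^N$ makes all coefficients nonnegative.
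\end{proof}

\subsection{Absorbing spaces of small width}

By Lemma~\ref{lem.split} and Theorem~\ref{thm.GH}, all but boundedly many terms of~\eqref{eq.levels} are saturated.
The next result handles the rest.
Its constants do not depend on $d$.

\begin{theorem}
\label{thm.absorb}
Let $b=s^i$ with $i\geq1$, and let $\ell$ be a prime dividing $s$.
There are a smooth $A$ and a positive integer $c$ not divisible by $\ell$ with the following property.
Every positive integer has a positive multiple $t$ such that any orthogonal sum of $c$ spaces of width $b$ and $t$ spaces of width $A$ is saturated.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm.arrays} with a prime $p\neq\ell$ dividing $s$.
Put $\eta=b\nu u^2$ and $A=b^2\eta$.
Call arrays with parameter $\eta$ \textit{fine}, and arrays with parameter $\eta/b$ \textit{coarse}.
By part (a), there are coarse arrays of both kinds whose orders are at most $\eta$ and are prime to $\ell$.
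Since $4$ divides $b$, there is also a fine short array of order $m\leq b\eta$ such that $m/\gcd(m,b)$ is prime to $\ell$.
Choose $c_0$ prime to $\ell$ such that both coarse orders divide $c_0$ and $m$ divides $bc_0$.
Fix a fine long array of order at most $b\eta$, and let $t_2$ be a large multiple of its order and of $m$.

Cut the $b\eta$ sites into $\eta$ \textit{groups} of $b$ consecutive sites, and also into $b$ \textit{blocks} of $\eta$ consecutive sites.
We form three collections of sets.
\begin{enumerate}
\item[(1)]
Take each block $c_0$ times, as a short set.
\item[(2)]
Take the first $c_0$ terms of the cyclic list of groups, and cut them into runs on which the coarse short array is placed.
Do the same for the coarse long array.
Replacing groups by their sites gives $c_0$ short sets and $c_0$ long sets.
Let $r_j$ be the number of these terms that contain site $j$.
\item[(3)]
List the sites cyclically $t_2$ times, and cut the list into runs on which the fine long array is placed.
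Do the same for the fine short array, after discarding the first $bc_0$ terms.
Site $j$ is then used $t_2-r_j$ times by fine short arrays.
\end{enumerate}
There are $b\eta t_2+c_0$ sets of each kind.
The number containing site $j$ is
\begin{equation*}
c_0+r_j\eta+t_2(b-1)\eta+(t_2-r_j)\eta=b\eta t_2+c_0.
\end{equation*}
By Lemma~\ref{lem.match}, we obtain matched sets by taking $\pi$ copies of (1)--(3) and adding a $t_3$-uniform family of fine placements.
Put $c=\pi c_0$ and $t=\pi t_2+t_3$.
Then $\ell$ does not divide $c$, and $t_2$ and $t_3$ may be taken divisible by any given integer.

Now take an orthogonal sum as in the statement, with the spaces of width $A$ defined by $\varphi_1,\dotsc,\varphi_t$.
Index the $A$ intervals in order as $I_{j,x}$, with $j$ a site and $x\in\calB$.
Scale the inner product so that their indicators are unit vectors.
For a nontrivial $\gamma$, put $\bfe_{j,\tau,x}=\bfone_{I_{j,x}}\cdot(\gamma\circ\varphi_\tau)$.
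We attach vectors satisfying~\eqref{eq.Gram} to all of our sets.

The fine placements are treated as at the start of this section.
At site $j$, they leave $\pi r_j$ of the vectors $\bfe_{j,\tau}$ unused.
So each occurrence of a group in the $\pi$ copies of (2) can be given its own $b$ such vectors, one at each of its sites.
These are orthogonal with squared norm $b$.
Let the coarse long array act on these $b$ vectors, and let the coarse short array act on their sum.
As the parameter is $\eta/b$, equation~\eqref{eq.Gram} holds again.
Finally, each of the $c$ spaces of width $b$ supplies, for each block, a vector $\bfv$ of squared norm $b\eta$ supported on that block.
We attach these to the sets from (1).

Vectors attached to different sets are orthogonal.
So the complementary pairs give $b(b\eta t+c)=At+bc$ orthogonal vectors $\bfv+\bfv_x$.
Each has the form $\gamma\circ\varphi$, where $\varphi$ does not depend on $\gamma$: on every $I_{j,x}$, it is a constant plus one of the given functions.
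Each $\varphi$ is balanced, since $\gamma\circ\varphi\perp\bfone$ for all nontrivial $\gamma$.
Vectors belonging to different characters lie in orthogonal subspaces.
We thus have $At+bc$ orthogonal spaces of width $1$, and they fill the given sum by a dimension count.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main}}

Choose $j_0$ so that a $\GH(s^j)$ exists for all $j\geq j_0$.
Then $S_j$ is saturated for $j=0$ and for $j\geq j_0$.
It suffices to show that, for each $1\leq i<j_0$, the space $S_i\oplus S_j$ is saturated for all large $j$.
Indeed, for large $d$ we can then pair these $S_i$ with distinct terms of~\eqref{eq.levels}.

Let $b=s^i$.
For each prime $\ell$ dividing $s$, take $A_\ell$ and $c_\ell$ from Theorem~\ref{thm.absorb}.
By Theorem~\ref{thm.GH}, there is a power $N$ of $s$ for which a $\GH(N)$, a $\GH(N/b)$ and every $\GH(N/A_\ell)$ exist.
By Lemma~\ref{lem.split}, a space of width $N$ is saturated.
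It can also be split into $N/b$ spaces of width $b$, or into $N/A_\ell$ spaces of width $A_\ell$.
Take $t_\ell$ in Theorem~\ref{thm.absorb} to be a multiple of $N/A_\ell$.

The greatest common divisor of the $c_\ell$ is prime to $s$.
Hence there are nonnegative integers $k$ and $k_\ell$ with
\begin{equation*}
1+k\frac Nb=\sum_\ell k_\ell c_\ell.
\end{equation*}
For large $j$, split $S_j$ into $s^j/N$ spaces of width $N$.
Split $k$ of these into spaces of width $b$.
For each $\ell$, split some of the others to obtain exactly $k_\ell t_\ell$ spaces of width $A_\ell$.
Together with $S_i$, these pieces can be grouped into sums that are saturated by Theorem~\ref{thm.absorb}.
The remaining spaces of width $N$ are saturated as well.
\qed

\medskip
We note two consequences, for large $d$, with $n=s^d$ and $k=\frac{n-1}{s-1}$.
Wallis's construction~\cite{Wallis71} gives a symmetric design with parameters $(n(k+1),\frac nsk,\frac n{s^2}(k-1))$.
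Also, normalize a $\GH(n)$ so that its first row is constant.
Let $h$ range over the exponents of its other rows, and let $\varphi$ range over our $k$ functions.
The squares $(x,y)\mapsto\varphi(x)+h(y)$ form a complete set of $(n-1)^2/(s-1)$ mutually orthogonal frequency squares on $s$ symbols.

\section{Constructions of arrays}

It remains to prove Theorem~\ref{thm.arrays}.
Fix $b$ and $p$.
Let $\calK$ be a field of characteristic $p$ and order $q$, and put $w=q^2$.
We write monomials over the additive group of $\calK$ as $y^k$, and its characters as $\kappa$.

Our arrays will consist of blocks indexed by a vector space over $\calK$.
On functions that are constant on blocks, they act as a multiple of an integer orthogonal matrix.
On the remaining functions, translations by $\calK$ provide the cancellation.

\subsection{Orthogonal designs over $\calK$}

A \textit{$\calK$-design} is a square matrix $\bfD$ with entries of the form $0$, $y^k\xi_j$ or $y^k\overline{\xi_j}$.
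It has \textit{form} $Q$ if $\bfD\bfD^*=Q(\xi)\bfI$ at every nontrivial $\kappa$, for all complex values of the variables $\xi_j$.

\begin{lemma}
\label{lem.OD}
Fix $q$, $r$ and $C$.
For all large $h$ and all integers $0\leq n_1,\dotsc,n_r\leq\exp(C2^h)$, there is a $\calK$-design with form
\begin{equation*}
w^h\Bigl(w|\xi_0|^2+\sum_{j=1}^rn_j|\xi_j|^2\Bigr).
\end{equation*}
Its order divides $4^{2^h}$ times a power of $p$, and the entries involving $\xi_0$ form the pattern $\bfI\otimes\bfJ_{w^{h+1}}$.
\end{lemma}

\begin{proof}
Choose $\delta\in\calK$ so that the first of the quadratic forms
\begin{equation*}
R_1=a_1^2+a_1a_2+\delta a_2^2,\quad
R_2=a_1^2+a_1a_2,\quad
R_3=a_1a_2+\delta a_2^2,\quad
R_4=a_1a_2
\end{equation*}
is anisotropic.
The others are products of two independent linear forms.
So for nontrivial $\kappa$, the sum $\sum_{a\in\calK^2}\kappa(R_j(a))$ is $-q$ if $j=1$ and is $q$ otherwise.
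Let $L_j$ be the matrix of the polar form of $R_j$, and define $\bfH_j(a,a')=y^{R_j(L_j^{-1}(a-a'))}$ on $\calK^2$.
Completing the square, the eigenvalue of $\bfH_j$ at the vector $a\mapsto\kappa(v\cdot a)$ is $\kappa(-R_j(v))$ times the sum above.
Since $R_3-R_1=R_4-R_2$,
\begin{equation*}
\bfH_j^{}\bfH_j^*=w\bfI,
\qquad
\bfH_1^{}\bfH_3^*+\bfH_2^{}\bfH_4^*=0.
\end{equation*}
Start with a $1\times1$ design in one variable.
Given copies $\bfD$ and $\bfD'$ of the current design in disjoint sets of variables, put $\bfX=\bfD\otimes\bfI$ and $\bfY=\bfI\otimes\bfD'$.
These commute, so
\begin{equation*}
\begin{bmatrix}\bfX\otimes\bfH_1&\bfY\otimes\bfH_2\\\bfY^*\otimes\bfH_3&\bfX^*\otimes\bfH_4\end{bmatrix}
\end{equation*}
is again a design.
After $h$ steps we have a design $\bfD^{(h)}$ in $2^h$ variables, with order $(2w)^{2^h-1}$ and form $w^h\sum|\xi_j|^2$.
After reordering, its first variable has pattern $\bfI\otimes\bfJ_{w^h}$.

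Choose $g$ and $h_0$ with $\exp(2rC)<w^g\leq2^{h_0}$.
Setting the variables of $\bfD^{(h_0)}$ to $0$ or $1$ gives a weighing matrix over $\calK$ of weight $aw^{h_0}$, for each $1\leq a<w^g$.
Let these matrices, and sufficiently many copies of $\bfH_4$, act on separate tensor factors.
Their products include commuting weighing matrices of weights $1$, $w$ and $aw^{h_0+k}$, for all the $k$ we need.
Expanding $\lfloor n_j/w^{h_0}\rfloor$ in base $w^g$ writes $n_j$ as a sum of at most $w^{h_0}+1+2^h/(2r)$ of these weights.
For large $h$, there are fewer than $2^h$ terms in all.

In $\bfD^{(h)}$, replace the first variable with $\xi_0(\bfI\otimes\bfH_4)$.
For each term of each $n_j$, replace another variable with $\xi_j$ times the matrix of that weight.
Set the remaining variables to zero, and replace conjugates with adjoints.
The substituted matrices are normal and commute, so the result has the stated form.
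For large $h$ its order is as claimed.
\end{proof}

\subsection{Filters with a prescribed sum}

Let $\mathcal R=\bbZ\calG/(\sum_gz^g)$.
Short tiles lie in the ring $\calA=\mathcal R$.
Long tiles lie in the commutative ring $\calA=\bbZ\calB/(\sum_xz^x)\otimes\mathcal R$, where the tile given by $f$ is $\sum_xz^x\otimes z^{f(x)}$.
This ring records the action of a tile on the vectors orthogonal to $\bfone$.
In these terms, \eqref{eq.array} reads $\bfPhi\bfPhi^*=\beta\eta\bfI$ over $\calA$, where $\beta=1$ for short arrays and $\beta=b^2$ for long ones.

Let $T_1$ and $T_2$ be the long tiles given by $f(x)=x_1$ and $f(x)=\theta x_1$.
For nontrivial $\gamma$, the characters $\gamma(x_1)$ and $\gamma(\theta x_1)$ are distinct and nontrivial.
So $T_1/b$ and $T_2/b$ are mutually orthogonal projections.
Below, $\Pi$ denotes either $1$ or, for long tiles, the projection $\Pi_0=1-(T_1+T_2)/b$.
Let $\calN$ be the additive group generated by the elements $TT^*$, where $T$ is a tile.

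\begin{lemma}
\label{lem.span}
For every sufficiently large power $\mu$ of $s$, the element $\mu\Pi$ is $2s$ times an integer combination of tiles, and $\mu^2\Pi\in4s\calN$.
\end{lemma}

\begin{proof}
This is clear for short tiles.
For long tiles, $T_jT_j^*=bT_j$, so it suffices to find a smooth integer in the span of the tiles and another in $\calN$.
Exchanging two values of $f$ changes a tile by $(z^x-z^{x'})\otimes(z^g-z^{g'})$, and any such element arises this way.
Putting $x=0$ and $g=0$, and summing over $x'$ and $g'$, gives $bs$.

For $\calN$, first let $b=s$, so that $\calA=\mathcal R\otimes\mathcal R$.
The monomials $z^g$ with $g\neq0$ form a basis of $\mathcal R$.
Let $\rho:\mathcal R\to\bbZ$ send each of them to $1$, so that $\rho(1)=1-s$.
Perform two disjoint exchanges independently, and take the alternating sum of the four resulting elements $TT^*$.
We obtain $X+X^*$, where $X$ is an arbitrary tensor product of two of the generators in Lemma~\ref{lem.differences}.
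Thus $s^2(X+X^*)\in\calN$ for all $X\in\ker\rho\otimes\ker\rho$.
Both $\rho\otimes1$ and $1\otimes\rho$ send $TT^*$ to $-s^2$.
We may therefore take $X=(s-1)TT^*-s^2$, which gives $2s^4\in\calN$.

For $b=s^i$, fix a nonempty $I\subseteq\{1,\dotsc,i\}$ and use the functions $f(x)=\sum_{j\in I}f_j(x_j)$, with each $f_j$ a bijection.
By the case $b=s$, the group $\calN$ contains a smooth multiple of the projection onto the characters of $\calB$ that are nontrivial on exactly the coordinates in $I$.
These projections sum to $1$.
\end{proof}

A related integrality question, for sharply $2$-transitive sets, is studied in~\cite{MullerN11}.
Fix such a $\mu\geq s^2$ for both kinds of tiles.

A \textit{filter} is an element $F=\sum_{k\in\calK}F(k)y^k$ in which each $F(k)$ is a tile or zero.
Its \textit{sum} is $\sum_kF(k)$.
It is \textit{null} if its sum is zero and fewer than $4s$ of the $F(k)$ vanish.
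Since the \textit{orbit} $\{z^gT\}_{g\in\calG}$ of any tile $T$ sums to zero, we can make null filters by nearly filling $\calK$ with orbits.
Let $F_1,\dotsc,F_r$ be all of the null filters.

\begin{lemma}
\label{lem.complete}
Let $q$ be sufficiently large.
For each $\Pi$ and each integer $a$ with $|a|\leq b$, there is a filter $F_0$ with sum $a\mu\Pi$, equal to zero if $a=0$, with the following property.
For every sufficiently large multiple $c$ of $w\mu^2$, there are integers $0<n_j\leq2c$ such that, at every nontrivial $\kappa$,
\begin{equation*}
wF_0^{}F_0^*+\sum_{j=1}^rn_jF_j^{}F_j^*=c.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\calL$ be the additive subgroup of $\calA\calK$ generated by the $F_jF_j^*$.
Write $X\approx Y$ when $p(X-Y)\in\calL$.
Fix $k_0\neq0$, and for $X\in\calA$ put $\langle X\rangle=Xy^{k_0}+X^*y^{-k_0}$.

Given tiles $T,T'$ and four distinct positions, some null filter has $T$, $T'$ and two zeros in these positions.
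Move $T$ to one of the empty positions and $T'$ to the other, independently, and take the alternating sum of the four elements $FF^*$.
By Lemma~\ref{lem.differences},
\begin{equation}
\label{eq.move}
Xy^k+X^*y^{-k}\approx\langle X\rangle\approx\langle X^*\rangle
\end{equation}
for all $k\neq0$ and all integer combinations $X$ of products $TT'^*$.

Suppose that a filter $F$ contains each tile $T$ exactly $2a_T$ times.
Put $X=\sum a_TT$ and $Y=\sum a_TTT^*$.
Applying~\eqref{eq.move} to every unordered pair of positions gives
\begin{equation}
\label{eq.count}
FF^*\approx2Y+\langle2XX^*-Y\rangle.
\end{equation}
Apply this to two null filters made of doubled orbits, one having one more doubled orbit than the other.
Subtracting shows that $2Y\approx\langle Y\rangle$ for all $Y\in s\calN$.
For such $Y$,
\begin{equation*}
2Y\sum_{k\in\calK}y^k\approx2Y+(q-1)\langle Y\rangle\approx2qY.
\end{equation*}
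Hence the image $\overline\calL$ of $\calL$ modulo $\sum_ky^k$ contains $2pqs\calN$.
In particular, it contains $w\mu^2$.

By Lemma~\ref{lem.span}, $a\mu\Pi=\sum2a_TT$ with every $a_T$ divisible by $s$.
Adding orbits makes the $a_T$ nonnegative.
For large $q$, there is a filter $F_0$ with these multiplicities.
For it, both $Y$ and $XX^*=a^2\mu^2\Pi/4$ lie in $s\calN$.
So~\eqref{eq.count} gives $F_0F_0^*\approx4XX^*$, and therefore $wF_0F_0^*\in\overline\calL$.
The required equation thus has an integer solution for every multiple $c$ of $w\mu^2$.

To make it positive, we show that $\sum_jF_jF_j^*$ is a positive integer $c_*$ at all nontrivial characters.
View filters as $\{0,1\}$-valued functions on $\calK\times\calB\times\calG$, omitting $\calB$ for short tiles.
A filter has sum zero exactly when, for each member of $\calB$, all members of $\calG$ occur equally often.
So the null filters are permuted by the product of the symmetric groups of these sets.
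This product acts irreducibly on the span of the products of nontrivial characters.
By Schur's lemma, $\sum_jF_jF_j^*$ is a constant.
It is positive, and it is an integer since it has integer coefficients.
Now fix one integer solution for each $c$ with $0\leq c<w\mu^2c_*$.
Adding $w\mu^2$ to every $n_j$ increases $c$ by $w\mu^2c_*$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.arrays}(a)}

\textit{Parameters.}
Fix $q>\max(4sb,p^{4s})$ for which Lemma~\ref{lem.complete} holds for both kinds of tiles.
Fix any smooth square $\nu_0$ divisible by $\mu^2$.
Take $h$ large, and then let $e$ be a large multiple of $4^{2^h}$.
Put
\begin{equation*}
\nu=\nu_0^{2^h},\qquad
W=w^{h+1},\qquad
\omega=\beta\lambda\nu q^2/\mu^2,\qquad
u=q^e.
\end{equation*}
Then $W$ divides $\omega$, and $(u/q)^2\mu^2\omega=\beta\eta$.

For each $|a|\leq b$, apply Lemma~\ref{lem.complete} with $\Pi=1$, taking $c=\mu^2\omega/w^h$ if $a=0$ and $c=W^2\mu^2\omega/w^h$ otherwise.
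Since $\log c=O(2^h)$, we can substitute the filters for the variables of a design from Lemma~\ref{lem.OD}.
This gives matrices of filters $\bfD_a$ such that, at nontrivial $\kappa$,
\begin{equation}
\label{eq.D}
\bfD_0^{}\bfD_0^*=\mu^2\omega\bfI,
\qquad
\bfD_a^{}\bfD_a^*=W^2\mu^2\omega\bfI\quad(a\neq0).
\end{equation}
The entries in the diagonal $W\times W$ blocks of $\bfD_a$ have sum $a\mu$.
All other entries are null or zero.
Let $m_a$ be the order of $\bfD_a$, and let $w_0$ be the number of nonzero entries in each row of $\bfD_0$.

\smallskip
\textit{An integer matrix.}
We need an $n_0\times n_0$ integer matrix $\bfM$ with $\bfM\bfM^{\mathrm T}=\omega\bfI$.
Its entries must have modulus at most $b$, and every row and column must have the same number $n_1$ of nonzero entries.
Putting $n_2=\frac{u-1}{q-1}-n_1W$, we also require that
\begin{equation}
\label{eq.divisibility}
m_0\mid n_0n_2,
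\qquad
m_a\mid\#\{(j,j'):\bfM(j,j')=a\}\quad(a\neq0).
\end{equation}
We give two choices, neither depending on $e$.

For the first, start from $[1]$ and iterate $\bfM\mapsto\left[\begin{smallmatrix}\bfM&\bfI\\\bfI&-\bfM^{\mathrm T}\end{smallmatrix}\right]$.
Each step adds $1$ to the weight and doubles the order.
Once the weight is $\omega$, take a direct sum of $\prod_am_a$ copies.
Then $n_0$ has no prime factors other than $2$ and $p$.

For the second, note that $\omega/\lambda$ is a square.
A tensor product of matrices from Lemma~\ref{lem.real} has this weight and odd order.
If $\lambda>1$, tensor it with the $4\times4$ matrix of an integer quaternion of norm $\lambda$.
Then take a direct sum of $p^k$ copies, with $k$ large.
This gives~\eqref{eq.divisibility} at the prime $p$, so it remains to check divisibility by $4^{2^h}$ when $p$ is odd.
For $\ell=2$, use the circulant with first row $(-1,1,1,0,1,0,0)$.
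It occurs as a factor more than $2^{h+1}$ times.
If $N_a$ counts the entries equal to $a$, each occurrence multiplies $N_a+N_{-a}$ by $28$, $N_a-N_{-a}$ by $14$, and $n_1$ by $4$.
So $4^{2^h}$ divides $N_a$ and $n_1$.
It also divides $\frac{q^e-1}{q-1}$, by the choice of $e$.

The greatest common divisor of the two values of $n_0$ divides $4$ times a power of $p$, and is a power of $p$ if $\lambda=1$.

\smallskip
\textit{Ports.}
A \textit{port} is a surjective linear map $L:\calK^e\to\calK\times\calK^k$.
It is \textit{narrow} if $k=0$ and \textit{wide} if $q^k=W$.
Its \textit{space} consists of the functions $\phi\circ L$ for which $\phi$ sums to zero in its first argument.
Take the $n_1$ wide ports $x\mapsto(x_j;x_{e-k+1},\dotsc,x_e)$, $1\leq j\leq n_1$.
Each accounts for the nontrivial characters on $W$ lines of the dual of $\calK^e$, and no line occurs twice.
Take a narrow port for each of the other $n_2$ lines.
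The spaces of these ports, together with the constants, form an orthogonal decomposition of the functions on $\calK^e$.

Given a $q^k\times q^k$ matrix of filters, replace each filter by its $\calK$-circulant matrix.
This gives a matrix $Z$ of tiles and zeros, indexed by $\calK\times\calK^k$.
Its \textit{pullback} along ports $L$ and $L'$ is the $\calK^e\times\calK^e$ matrix with entries $Z(L(x),L'(x'))$.
Suppose that all the filters have the same sum $\sigma$.
Then the pullback multiplies constants by $(u/q)\sigma$.
From the space of $L'$ to the space of $L$, it acts as $u/q^{k+1}$ times $Z$.
It annihilates the spaces of the other ports.

\smallskip
\textit{Assembly.}
Let $P$ be a large prime, and call the members of $\bbZ_{n_0}\times\bbZ_P$ \textit{vertices}.
The array $\bfPhi$ has one $\calK^e\times\calK^e$ block for each ordered pair of vertices.
The pair $((j,x),(j',x'))$ has \textit{type} $(j,j',x'-x)$.
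We distribute copies of the $\bfD_a$ among the vertices so that each port at each vertex is used once as a row and once as a column, and no block is filled twice.

Using~\eqref{eq.divisibility}, divide the entries of $\bfM$ equal to $a\neq0$ into classes of size $m_a/W$.
Give all the nonzero entries labels in $\bbZ_P$ whose differences are distinct and nonzero.
Consider a class with entries at $(j_\alpha,j_\alpha')$ and labels $x_\alpha$.
For each $x\in\bbZ_P$, take a copy of $\bfD_a$, and assign its $(\alpha,\alpha')$th $W\times W$ block to the pair $((j_\alpha,x+x_\alpha),(j'_{\alpha'},x+x_{\alpha'}))$.
No pair is assigned twice, and the number of types involved does not depend on $P$.
Each vertex occurs $n_1$ times as a row and $n_1$ times as a column.
Give these occurrences the wide ports, and fill the blocks with the corresponding pullbacks.

Next put $g=m_0/\gcd(m_0,n_0)$, which divides $n_2$.
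Let $\bfD$ be a direct sum of copies of $\bfD_0$ of total order $n_0g$.
It has $N=n_0gw_0$ nonzero entries.
Take $P\equiv1\bmod N$.
Label the rows and columns of $\bfD$ by vertices so that each member of $\bbZ_{n_0}$ occurs $g$ times on each side.
By Lemma~\ref{lem.cyclotomy}, we can arrange that the $\bbZ_P$-differences at the nonzero entries lie in distinct cosets of the $N$th powers.

Shift the $\bbZ_{n_0}$-labels of the rows by one constant and those of the columns by another, and multiply all $\bbZ_P$-labels by a nonzero $N$th power.
The $P$ translates of the result under $\bbZ_P$ form a \textit{layer}.
A layer meets each vertex $g$ times on each side.
There are $n_0^2(P-1)/N$ layers, and each pair whose type has nonzero last coordinate is filled by exactly one of them, exactly once.
Only boundedly many layers meet the pairs assigned earlier.
So we can choose $n_2/g$ layers that avoid those pairs, provided
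\begin{equation}
\label{eq.P}
n_0P\geq n_2w_0+O(1),
\end{equation}
where the constant does not depend on $e$.
Give their rows and columns the narrow ports, and fill in the pullbacks.
All remaining blocks are zero.

On the functions that are constant at each vertex, $\bfPhi$ acts as $(u/q)\mu\,\bfM\otimes\bfI_P$.
On the port spaces it is an orthogonal sum of copies of $(u/q)\bfD_0$ and $(u/qW)\bfD_a$.
By~\eqref{eq.D}, $\bfPhi\bfPhi^*=\beta\eta\bfI$.
So $\bfPhi$ is an array with parameter $\eta$ and order $m=n_0Pu$.

\smallskip
\textit{The order.}
As $e\to\infty$, there are arbitrarily many primes $P\equiv1\bmod N$ that satisfy~\eqref{eq.P} with $n_0P=(1+o(1))n_2w_0$.
Each row of $\bfPhi$ has at least $n_2w_0u(1-4s/q)$ tiles, and at most $(b-1)\eta$.
Since $q>4sb$,
\begin{equation}
\label{eq.dense}
m\leq(1+o(1))\frac{(b-1)\eta}{1-4s/q}\leq(b-\varepsilon)\eta
\end{equation}
for some fixed $\varepsilon>0$ and all large $e$.
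Using different primes $P$ for the two choices of $\bfM$ proves~(a).
\qed

\subsection{Proof of Theorem~\ref{thm.arrays}(b)}

So far $\nu_0$ was arbitrary.
Run the construction once for short tiles, with $\mu^2$ in the role of $\nu_0$, and now let $\nu_0$ be the resulting value of $\nu u^2$.
Weighing matrices of weight $\lambda\nu_0$ then exist for all $\lambda$ dividing $b$.
Taking tensor products gives one of weight $\lambda\nu$.

We modify the construction of a long array.
Use $\Pi_0$ in place of $1$, and take the first choice of $\bfM$.
After forming direct sums, we may assume that there are weighing matrices $\bfPsi_1$ and $\bfPsi_2$ of weight $\lambda\nu$, with the same order as $\bfM$ and at least four direct summands each.
Choose columns $j_0,j_1$ of $\bfPsi_1$ with disjoint supports, and likewise columns $j_0',j_1'$ of $\bfPsi_2$.
Permute the rows of $\bfPsi_2$ so that exactly one row $j_*$ meets a support from each pair, and so that it meets those of $j_0$ and $j_0'$.

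Carry out the assembly with $\bfM\otimes\bfI_3$ in place of $\bfM$.
Let $\mathbf C$ be a cyclic permutation matrix of order $3$.
For $k=1,2$, each entry $z^g$ of $\bfPsi_k\otimes\mathbf C^k\otimes\bfI_P$ lies at a pair of vertices whose block is still zero.
Fill that whole block with the tile $z^gT_k$.
The action on the port spaces is unchanged.
The action on the constants is the tensor product of $\bfI_P$ with
\begin{equation*}
(u/q)\mu\,\Pi_0(\bfM\otimes\bfI_3)+uT_1(\bfPsi_1\otimes\mathbf C)+uT_2(\bfPsi_2\otimes\mathbf C^2).
\end{equation*}
Since $u^2b^2\lambda\nu=\beta\eta$, we again have a long array, and it satisfies~\eqref{eq.dense}.

Fix one copy of $\bfPsi_1$ and the copy of $\bfPsi_2$ with the same row vertices, and regard $j_*,j_0,j_1,j_0',j_1'$ as vertices.
Exchange columns $j_0$ and $j_1$ of the first copy, and independently columns $j_0'$ and $j_1'$ of the second.
This gives four long arrays.
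Let $\Delta$ be the alternating sum of their multisets of row supports.
All rows cancel except the $u$ rows at $j_*$.

Let $I$ be a set of $k$ columns that includes a column at $j_0$ and a column at $j_0'$.
The only terms of $\Delta$ that can contain $I$ are rows at $j_*$ of the unaltered array.
Place all four arrays by the same injection.
If $m+k\leq b\eta$, move the columns in $I$ independently to $k$ unused sites, and take the alternating sum.
Rows not containing $I$ cancel.
Each row containing $I$ contributes a $k$-cube, and these cubes all have the same pairs.
Their sum lies in the group $\Lambda$ of combinations of long sets that come from signed families using each site zero times.
Note that $\Lambda$ is invariant under permutations of the sites.

We first choose $I$ to isolate one row.
Since $q>p^{4s}$, there is a null filter with at least three zeros, in positions that are linearly independent over the prime field.
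No nonzero translation preserves its support.
Since all $n_j$ in Lemma~\ref{lem.complete} are positive, a translate of this filter or its adjoint occurs in every row of $\bfD_0$.
Fix a row $x_*\in\calK^e$ at $j_*$ and a narrow port $L$.
In the block where $L$ meets this filter, take one column from the support of row $x_*$ for each value that the column port takes there.
Row $x$ contains these columns only if $L(x)=L(x_*)$.
Doing this for $e$ linearly independent narrow ports gives a set $I$ of $k_*\leq eq+2$ columns that is contained in row $x_*$ alone.
For large $e$ we have $k_*\leq u$, and $m+k_*\leq b\eta$ by~\eqref{eq.dense}.
Hence $\Lambda$ contains one $k_*$-cube, and so all of them.

Now let $2\leq k<k_*$, and suppose that $u^j$ times every $(k+1)$-cube lies in $\Lambda$.
Two $k$-cubes with the same pairs differ by a sum of $(k+1)$-cubes, since their bases are connected by single exchanges.
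Choose $I$ to consist of $k$ columns at $j_0$ and $j_0'$.
All $u$ rows at $j_*$ contain it, so $\Lambda$ contains a sum of $u$ cubes with the same pairs.
Therefore $u^{j+1}$ times every $k$-cube lies in $\Lambda$.
Descending to $k=2$ and applying Lemma~\ref{lem.trades} proves (b), with $\pi=u^{k_*-2}$.
\qed

\medskip
We used the evenness of $s$ throughout this section.
Divisibility by $4$ gave the unit $\theta$, and also the fine short array in Theorem~\ref{thm.absorb}.
Some hypothesis of this sort is necessary, since there is no affine design with $s=6$~\cite{Shrikhande53}.
Our argument does not cover odd $s$, nor values such as $s=10$.
The dimensions it requires are enormous, and it says nothing about $d=2$.

\appendix

\section{Proofs of Lemmas~\ref{lem.differences} and~\ref{lem.trades}}

For Lemma~\ref{lem.differences}, work modulo the given subgroup.
Putting $a=y-x$, the generators say that $\epsilon(a)=z^{g+a}-z^g$ does not depend on $g\notin\{0,-a\}$.
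Choosing $g\notin\{0,-a,-a-a'\}$ gives $\epsilon(a+a')=\epsilon(a)+\epsilon(a')$.
Thus $n(z^g-z^h)=\epsilon(n(g-h))=0$ for nonzero $g$ and $h$.

For Lemma~\ref{lem.trades}, work modulo the $2$-cubes.
The $(r-1)$-sets $S$ that avoid two points $x$ and $y$ are connected by single exchanges.
So $\epsilon(x,y)=[S\cup\{x\}]-[S\cup\{y\}]$ does not depend on $S$.
Choosing $S$ to avoid three points gives $\epsilon(x,y)+\epsilon(y,y')=\epsilon(x,y')$.
Hence $\epsilon(x,y)=\epsilon(x)-\epsilon(y)$ for suitable elements $\epsilon(x)$.
It follows that $[S]-\sum_{x\in S}\epsilon(x)$ is the same for all $r$-sets $S$.
The coefficients of a trade sum to zero at each point, and so also in total.
Every trade therefore vanishes.

\end{document}
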